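\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\WW}{\mathcal W}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathcal D}
\newcommand{\Wl}{\WW_{\mathrm{loc}}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Herman curves of unbounded type]
{A priori bounds for Herman curves of unbounded type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove \emph{a priori} bounds for unicritical Herman curves of arbitrary
inner and outer degrees, with no restriction on the rotation number.
As a result, every irrational number is realized by exactly one map of the
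family, and all the curves are uniform quasicircles.
Degeneration is controlled by a Gauss--Bonnet area count.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Preamble}

The method is adapted from the work of Kahn and Lyubich on elephant eye
combinatorics \cite{KL}. We borrow three ideas from it. The first is the one
behind their uniform thin-thick decomposition: conformal width is read off as
hyperbolic length, and the error is paid for by the Gauss--Bonnet area. The
second is that a leaf broken by a pullback counts twice. The third is to treat
a long translation region as one scale, with errors that do not see its length.

The near-degenerate regime is due to Kahn \cite{K}. Lemmas \ref{spread} and
\ref{decay} are forms of the Covering Lemma and the Quasi-Additivity Law of
\cite{QA}; we derive them from the area count. Waves and snakes come from Dudko
and Lyubich \cite{DL}, and breaking waves by bubbles is an idea of Lim \cite{L1}.

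\section{Introduction}

Fix integers $d_0,d_\infty\ge2$, put $D=d_0+d_\infty-1$, and consider the family
\[
 f_b(z)=-b\,\frac{\sum_{j=d_0}^{D}\binom Dj(-z)^j}
                 {\sum_{j=0}^{d_0-1}\binom Dj(-z)^j},\qquad b\in\C^*.
\]
The points $0$ and $\infty$ are fixed, with local degrees $d_0$ and $d_\infty$.
The only other critical point is $1$; it has local degree $D$, and $f_b(1)=b$.
A \emph{Herman quasicircle} of $f_b$ with rotation number $\theta\notin\mathbb Q$
is a quasicircle $H$ separating $0$ from $\infty$ that has a positively oriented
parametrization $\phi:\R/\Z\to H$ with
\[
 \phi(0)=1,\qquad f_b(\phi(x))=\phi(x+\theta).
\]

For $d_0=d_\infty$ the family contains Blaschke products, and the unit circle
provides examples for every $\theta$ by Yoccoz's theorem \cite{Yo}. For
$d_0\ne d_\infty$ there is no invariant circle to start from. Lim constructed
Herman quasicircles of any degrees and any combinatorics when $\theta$ has
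\emph{bounded type} \cite[Theorem C]{L1}, and proved that they are rigid
\cite{L2}. His bounds depend on the largest partial quotient of $\theta$, and he
leaves realization and rigidity for general irrational $\theta$ as an open
problem \cite[\S1.2]{L2}. Yang's Herman curves \cite{Y} are smooth, and have
special Brjuno rotation numbers of high type. Bounds uniform in $\theta$ are known
for neutral polynomials \cite{DL,DLZ}, where they concern almost invariant disks.
Near-parabolic quadratic-like renormalization is treated in \cite{KL,KKL}.

We solve Lim's problem for the unicritical combinatorics, in all degrees.

\begin{main}
For every irrational $\theta\in(0,1)$ there is exactly one $b=b(\theta)$ such that
$f_b$ has a Herman quasicircle with rotation number $\theta$. This curve is a
$K$-quasicircle, where $K$ depends only on $d_0$ and $d_\infty$. The parameter
$b(\theta)$ is continuous on the irrationals.
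\end{main}

The proof uses that the critical point has preimages of $H$ attached on both
sides. We make no claim about curves with several critical points.

\section{Laminations and areas}

Unless stated otherwise, constants $C$, $c$ and those implicit in $\asymp$ depend
only on $d_0,d_\infty$. Hyperbolic metrics have curvature $-1$. We write $\WW$
for extremal width and $\DD$ for the Dirichlet integral.

\subsection{Marked half-plane}

A \emph{wave} is a simple arc in a half-plane with both ends on the boundary
line. It lies \emph{over} an interval $G$ if $G$ is contained in the closed
interval between its ends.

\begin{lem}\label{over}
Let $G\subset J$ be intervals of Euclidean lengths $g$ and $h$. The waves over $G$
with an end in $J$ have width at most $\log(h/g)+C$.
\end{lem}

\begin{proof}
Let $G=[0,1]$. The waves with left end in $[-s,0]$ join two opposite sides,
$[-s,0]$ and $[1,\infty]$, of an ideal quadrilateral. Its width is at most
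$\frac1\pi\log(1+s)+C$. The right end is treated in the same way.
\end{proof}

Take a rectangle and a measurable set of its vertical leaves. On the leaf with
abscissa $t$ choose a segment of length $\ell(t)$, measurably in $t$. These
segments, or their images under a conformal map, form a \emph{lamination} $\FF$.
Its width, or \emph{weight}, is $\int dt/\ell(t)$. Weight is additive under
splitting the set of leaves, and does not decrease when leaves are shortened.

\begin{lem}\label{twice}
Suppose every leaf of $\FF$ contains two disjoint subarcs, which form laminations
$\FF'$ and $\FF''$. Then one of these has weight at least $2\WW(\FF)$.
\end{lem}

\begin{proof}
If $\ell'+\ell''\le\ell$ then $1/\ell'+1/\ell''\ge4/\ell$.
\end{proof}

\subsection{Width, length and area}

Let $I$ be a continuum in a conformal disk $V$. Its \emph{potential} is the
function harmonic in $V\setminus I$, equal to $1$ on $I$ and to $0$ on
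$\partial V$. The Dirichlet integral of the potential is the width $\WW(V,I)$ of
the paths from $I$ to $\partial V$.

\begin{lem}\label{area}
\textup{(i)} Let $u:V\to[0,1]$ be continuous, equal to $1$ on $I$, and harmonic
where $0<u<1$. Assume that $\{u\ge t\}$ is compact for $t>0$. Then
\[
 \WW(V,I)\le C+C\sqrt{\DD(u)\,\area_V\{u>1/2\}}.
\]

\textup{(ii)} If $v$ is the potential of $I$, then
$\area_V\{v>1/2\}\le16\,\WW(V,I)$.

\textup{(iii)} Let $F:V\to U$ be a proper holomorphic map of degree $N$ between
conformal disks. If $F$ is at most $d$-to-one on $E\subset V$, then
\[
 \area_VE\le d\,\area_UF(E)+2\pi N.
\]
\end{lem}

\begin{proof}
(i) By the co-area formula and the Cauchy--Schwarz inequality, some regular level
$\{u=t\}$ with $t>1/2$ has hyperbolic length
$\ell\le2\sqrt{\DD(u)\area_V\{u>1/2\}}$. This level contains a Jordan curve
surrounding $I$. Take the function that equals $1$ inside the curve and decreases
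to $0$ with unit slope outside it. Its Dirichlet integral is at most the area of
the unit neighborhood of the curve, which is at most $C(\ell+1)$.

(ii) The bottom of the spectrum of the hyperbolic plane is $1/4$, so
$\int v^2\,d\area_V\le4\DD(v)$.

(iii) We may assume that $F$ is a Blaschke product. Let $\rho$ be the hyperbolic
density and $\varphi=\log(\rho/F^*\rho)\ge0$. Away from the critical points,
$\Delta\varphi=\rho^2-(F^*\rho)^2\ge0$. At the $N-1$ critical points $\varphi$ has
logarithmic poles. It extends smoothly and symmetrically across the unit circle,
so its normal derivative there is zero. Green's formula gives the Gauss--Bonnet
identity $\int(\rho^2-(F^*\rho)^2)=2\pi(N-1)$.
\end{proof}

\section{Herman curve combinatorics}

\subsection{Description}\label{descr}

Let $f=f_b$ have a Herman quasicircle $H$. If $|b|$ is very large or very small,
then $b$ is attracted to $\infty$ or to $0$. So $b$ lies in a compact subset of
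$\C^*$, and $H$ in a compact annulus, both depending only on $d_0,d_\infty$.
The postcritical set is $H\cup\{0,\infty\}$. A rotation domain would have its
boundary in $H$, and hence would contain $0$ or $\infty$. Thus there is none, and
the Fatou set consists of the two superattracting basins.

Let $e(z)=\exp(2\pi iz)$ and $\Gamma=e^{-1}(H)$. Lifting $\phi$, we identify
$\Gamma$ with $\R$. Then $f$ acts on $\Gamma$ by $x\mapsto x+\theta$, and its
critical points on $\Gamma$ are the integers. \emph{Length} of an interval, and
distance along $\Gamma$, refer to this coordinate. The length of a wave is the
distance between its ends. Put
\[
 I(x,r)=[x-r,x+r],\qquad U(x,R)=\C\setminus\{y\in\Gamma:|y-x|\ge R\}.
\]
The domain $U(x,R)$ is a conformal disk.

Let $\Pi^+$ and $\Pi^-$ be the sides of $\Gamma$ that cover the sides of $H$
containing $\infty$ and $0$. Map each conformally onto a half-plane, commuting
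with $z\mapsto z+1$. This gives two more coordinates $\psi^\pm$ on $\Gamma$. The
corresponding lengths are denoted by $|G|_\pm$.

\subsection{Levels}

Let $p_n/q_n$ be the convergents of $\theta$, with $q_{-1}=0$, $q_0=1$. Put
$s_n=q_n\theta-p_n$ and $l_n=|s_n|$, so that $l_{-1}=1$. For $n\ge-1$ let
\[
 P_n=\{-k\theta:0\le k<q_{n+1}\}+\Z .
\]
This is the critical set of $f^{q_{n+1}}$ on $\Gamma$. The intervals between
consecutive points of $P_n$ are the \emph{atoms} of level $n$. We use the standard
facts that atoms have length $l_n$ or $l_n+l_{n+1}$, that $l_{n+2}<l_n/2$, and that
$q_{n+1}l_n\le1$. In particular, during $q_{n+1}$ steps an orbit comes within $l_n$
of every point modulo $1$, and an open interval of length $Ml_n$ covers an integer
at most $\lceil M\rceil$ times.

\subsection{Bubbles}

\begin{lem}\label{bubble}
There are a domain $\Omega\subset\Pi^+$ and a conformal isomorphism
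$\tilde f:\Omega\to\Pi^+$ that lifts $f$ and fixes the end at infinity, with the
following property. Each interval $(j,j+1)$, $j\in\Z$, is a free boundary arc of
$\Omega$, and on it
\[
 \tilde f(x)=x+\theta+j(d_\infty-1).
\]
The same holds for $\Pi^-$, with $d_0$ in place of $d_\infty$.
\end{lem}

\begin{proof}
Let $O$ be the side of $H$ containing $\infty$. The set $f^{-1}(H)$ consists of
$D$ loops based at $1$, and $H$ is one of them. The component of $f^{-1}(O)$
containing $\infty$ is a disk mapped with degree $d_\infty$, branched only at
$\infty$. The other components are mapped univalently, so each is bounded by one
loop. Since $f|H$ preserves orientation, $H$ borders a component of $f^{-1}(O)$
lying in $O$. If it were bounded by $H$ alone, it would be all of $O$. So it is
the component containing $\infty$. Remove $\infty$ and lift by $e$.
\end{proof}

The inverse of $\tilde f$ is a non-M\"obius conformal map of the half-plane into
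itself, so it has positive Schwarzian derivative wherever it is real and analytic.
Hence, in both coordinates $\psi^\pm$, \emph{the translation by $s_{n+1}$ has
negative Schwarzian derivative inside every atom of level $n$.}

\subsection{Pullbacks of slit planes}

\begin{lem}\label{tower}
Let $J=(x-R,x+R)$ with $2R<1$. Let $k$ be the number of $j\in[0,T)$ for which
$J+j\theta$ contains an integer. There are a conformal disk $V$ and holomorphic
maps $F_j:V\to U(x+j\theta,R)$, $0\le j\le T$, such that:
\begin{enumerate}
\item $e\circ F_j=f^j\circ e\circ F_0$, and $F_T$ is proper of degree $D^k$;
\item $F_0$ is locally injective;
\item $F_0^{-1}(\Gamma)$ is an arc that $F_0$ maps homeomorphically onto $J$, and
on it $F_j$ is $F_0$ followed by the translation of $\Gamma$ by $j\theta$.
\end{enumerate}
For $R'<R$, the component of $F_T^{-1}(U(x+T\theta,R'))$ meeting this arc is the
disk given by the lemma for $R'$.
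\end{lem}

\begin{proof}
For $T=0$ take $V=U(x,R)$. Suppose $V'$ and $F'_j$ are constructed for $x+\theta$
and $T-1$. The surface
\[
 \{(w,\zeta)\in V'\times\C^*: f(\zeta)=e(F_0'(w))\}
\]
is a branched cover of $V'$. It is branched only where $e(F_0'(w))=b$, and by (3)
there is at most one such $w$. Let $V$ be the component containing the copy of
$J$. It is a disk, of degree $D$ or $1$ over $V'$ according to whether $J$ contains
an integer. The projection to $\zeta$ is locally injective, and lifts by $e$ to
$F_0$. For $j\ge1$ let $F_j(w,\zeta)=F'_{j-1}(w)$. Property (3) persists because
$f|H$ is injective. The last assertion is clear from the construction.
\end{proof}

We regard $J$ as an arc in $V$. Let $I\subset J$ be a closed interval. Then
\begin{equation}\label{nolift}
 \WW(\text{paths that start in $I$ and do not lift to $V$ by $F_0$})\le\WW(V,I).
\end{equation}
Indeed, an initial part of such a path lifts to a path from $I$ to $\partial V$.
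An admissible metric on $V$ can be pushed forward with no change of area, by adding
the squares of the densities over each fiber. Note that paths from $I$ to
$\partial U(x,R)$ do not lift.

\section{Dynamical weights}

\subsection{Local weights and local fluxes}

Put $\WW(x;r,R)=\WW(U(x,R),I(x,r))$. The \emph{local weight} is
\[
 \Wl=\sup_{n,x}\WW(x;l_n,3l_n).
\]
The \emph{local flux} is
\[
 \Phi=\sup\ \log\frac{|I(z,100\,l_n)|_\pm}{|B|_\pm},
\]
taken over both signs, all $n\ge-1$, all $z\in P_n$, and all intervals
$B\subset I(z,100\,l_{n+1})$ of length $l_{n+1}$. Clearly $\Phi\ge1$. Since
$P_n\subset P_{n+1}$, for $z\in P_n$ and $B\subset I(z,100\,l_{n+k})$ of length
$l_{n+k}$, $k\ge1$, we have
\begin{equation}\label{chain}
 \log\frac{|I(z,100\,l_n)|_\pm}{|B|_\pm}\le k\,\Phi .
\end{equation}

Our goal is a uniform bound on $\Phi$. We start with a non-uniform one, by the
Herman--\'Swi\c{a}tek argument in the form given to it by Petersen \cite{P}.

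\begin{lem}\label{finite}
$\Wl$ and $\Phi$ are finite.
\end{lem}

\begin{proof}
In this proof constants depend on $H$. It suffices to consider levels with
$l=l_n<10^{-3}$. Let $\delta(x)$ be the Euclidean diameter of the arc $[x,x+l]$, and
$w(x)=\WW(x+l/2;\,l/2,\,3l/2)$. Since $\Gamma$ has bounded turning, a bound on
$w(x)$ is equivalent to a bound on $\delta(x)/\min(\delta(x-l),\delta(x+l))$.
Pulling potentials back by $F_k$ and using \eqref{nolift}, we get
$w(x)\le Cw(x+k\theta)$ for $0\le k\le2q_{n+1}$.

Let $y$ minimize $\delta$. Then $w$ is bounded at $y$, hence at $y-s_n$ and
$y-2s_n$. So $\delta\le C\delta(y)$ at these three points, and therefore on the
segment between $y$ and $y-2s_n$. Thus $w$ is bounded on this segment. Every orbit
visits it modulo $1$ within $q_{n+1}$ steps, so $w$ is bounded everywhere. This
bounds $\Wl$, and shows that adjacent arcs of length $l_n$ have comparable diameters.

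Let $z\in P_n$, $J=I(z,100\,l)$ and $\delta=\diam J$. Apply Lemma \ref{tower} with
$x=z$, $R=300\,l$, $T=q_{n+1}$. The degree is bounded, so $\WW(V,J)\le C$ and $J$ has
bounded hyperbolic diameter in $V$. Uniformize $V$ with center $z$. The maps
$(F_0-z)/\delta$ and $(F_T-p_{n+1}-z)/\delta$ are bounded at the center and omit a
continuum joining a bounded point to $\infty$, so they form a normal family. Limits
of the first map are non-constant, hence locally injective. So
$g=F_T\circ F_0^{-1}-p_{n+1}$ is holomorphic on the disk of radius $c\delta$ about
$z$, where $|g-z|\le C\delta$. Also $g'(z)=0$. If $|g(z)-z|/\delta$ were small,
$g$ would map the disk of radius $2|g(z)-z|$ about $z$ compactly into itself, and a
point of $H$ would be attracted to a cycle. So $|g(z)-z|\ge c\delta$. Hence every
$B$ in the definition of $\Phi$ has diameter at least $c\delta$. Since $\psi^\pm$ are
quasisymmetric on $\Gamma$, we get $\Phi<\infty$.
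\end{proof}

Let $u$ be the potential of $I(x,l_n)$ in $U(x,3l_n)$, extended by zero. We call
$\{u>1/2\}$ the \emph{core} of $I(x,l_n)$. Off $\Gamma$, the function $u$ is at most
the harmonic measure of $I(x,3l_n)$ in the corresponding side. So \emph{intervals
whose triples do not overlap have disjoint cores.}

\begin{lem}\label{snake}
Suppose that each of the two intervals of $I(x,R)\setminus I(x,r)$ contains $M$
non-overlapping intervals $I(y,3l_k)$, and that all the corresponding
$B=I(y,l_k)$ satisfy $\log(|I(x,R)|_\pm/|B|_\pm)\le\varphi$. Then
\[
 \WW(x;r,R)\le8\Wl/M+4M(\varphi+C).
\]
\end{lem}

\begin{proof}
Stop a path from $I(x,r)$ when it first reaches $\partial U(x,R)$, say on the right.
If it misses one of the intervals $B$ on the right, it contains a wave over $B$ in
$\Pi^+$ or $\Pi^-$ with an end in $I(x,R)$. By Lemma \ref{over}, such paths have
width at most $2M(\varphi+C)$. Otherwise the path meets all $M$ intervals. Put the
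metric $|\nabla u|$ on each of their cores. The path has length at least $M/2$, and
the area is at most $M\Wl$. So these paths have width at most $4\Wl/M$.
\end{proof}

\begin{cor}\label{WPhi}
$\Wl\le C\Phi$.
\end{cor}

\begin{proof}
Each interval of $I(x,3l_n)\setminus I(x,l_n)$ contains a point $z\in P_n$, and an
interval of length $l_n>100\,l_{n+14}$ ending at $z$. Place $16$ intervals next to
$z$ with $k=n+14$. By \eqref{chain} we can take $\varphi=14\Phi$. Hence
$\Wl\le\Wl/2+C\Phi$, and $\Wl$ is finite.
\end{proof}

\subsection{The translation region}

The next estimate does not depend on the length $l_{n-1}/l_n$ of the region.

\begin{lem}\label{transl}
Let $\nu\ge3$ be an integer with $6\nu\,l_n\le l_{n-1}$. Then for some $x$,
\[
 \WW(x;\nu l_n,3\nu l_n)\le C(\Phi+\log\nu).
\]
\end{lem}

\begin{proof}
Take an atom $\Delta$ of level $n-1$, and let $z$ be the endpoint at which $s_n$
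points into $\Delta$. Let $\Delta_k$, $1\le k\le a$, be all the intervals between
$z+(k-1)s_n$ and $z+ks_n$ that lie in $\Delta$. Fix a sign and put
$t_k=|\Delta_k|_\pm$. Both $t_2$ and $t_a$ are at least $e^{-\Phi}|\Delta|_\pm$.
We claim that
\begin{equation}\label{tk}
 t_k\ge\min(t_a,\,t_2/k^2),\qquad 2\le k\le a .
\end{equation}

Put $\sigma_k=t_k/(t_k+t_{k+1})$. The number $\tau_k=\sigma_{k-1}(1-\sigma_k)$ is a
cross-ratio of the endpoints of $\Delta_{k-1},\Delta_k,\Delta_{k+1}$. Since the
translation by $s_n$ has negative Schwarzian derivative, $\tau_k$ is non-increasing.
Compare $\sigma_j$ with $\bar\sigma_j=\frac12+\frac1{2j}$, for which
$\bar\sigma_{j-1}(1-\bar\sigma_j)=\frac14$. If $\sigma_j\le\bar\sigma_j$ for all
$j<k$, then $t_{j+1}/t_j\ge(j-1)/(j+1)$, and $t_k\ge t_2/k^2$. Otherwise take the
first $j<k$ with $\sigma_j>\bar\sigma_j$; note that $j\ge2$. Then $\tau_i<1/4$ for
all $i\ge j$, and inductively $\sigma_i>1/2$ for all $i\ge j$. So the $t_i$ decrease
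from $j$ on, and $t_k\ge t_a$. This proves \eqref{tk}.

Now apply Lemma \ref{snake} to $I(x,3\nu l_n)=\Delta_1\cup\dots\cup\Delta_{6\nu}$,
with $M=1$ and $\varphi=\Phi+2\log(6\nu)$, and use Corollary \ref{WPhi}.
\end{proof}

\subsection{Long-range weights}

For a path $\gamma$ starting at $y\in\Gamma$, let $\gamma_j$ be the lift of
$f^j\circ e\circ\gamma$ starting at $y+j\theta$. Given $x$, $R$ and $T$, say that
$\gamma$ \emph{escapes} if for some $j\in[0,T]$ the lift $\gamma_j$ does not exist or
leaves $U(x+j\theta,R)$.

\begin{lem}\label{spread}
Let $R=\la l_n<1/2$ with $\la\ge3$, and let $T\le sq_{n+1}$, $s\in\mathbb N$. Let
$\mathcal A$ be the hyperbolic area, in $U(x+T\theta,R)$, of the core of
$I(x+T\theta,l_n)$. Then the escaping paths that start in $I(x,l_n)$ have width at most
\[
 CD^{6s}\sqrt{\Phi\,(\mathcal A+C_{\la,s})}.
\]
\end{lem}

\begin{proof}
Take $V$ from Lemma \ref{tower}. Escaping paths do not lift to $V$, so by
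\eqref{nolift} it suffices to bound $\WW(V,I(x,l_n))$. The degree of $F_T$ is bounded
in terms of $\la$ and $s$. On the disk $V'\subset V$ corresponding to $R'=3l_n$, its
degree is $d\le D^{6s}$. Let $u$ be the potential that defines the core. Put
$\tilde u=u\circ F_T$ on $V'$ and $\tilde u=0$ elsewhere. Then
$\DD(\tilde u)\le d\,\Wl$, and Lemma \ref{area}(iii) gives
$\area_V\{\tilde u>1/2\}\le d\mathcal A+C_{\la,s}$. Apply Lemma \ref{area}(i) and
Corollary \ref{WPhi}.
\end{proof}

Below, $o(\Phi)$ stands for a term at most $C'\Phi^{3/4}$. Here $C'$ may depend on
auxiliary parameters such as $\la$, but never on $\theta$ or on the level.

\begin{lem}\label{decay}
If $\la\ge3$ and $\la l_n<1/2$, then
$\WW(x;l_n,\la l_n)\le C\la^{-1/8}\Phi+C_\la\sqrt\Phi$.
\end{lem}

\begin{proof}
By Corollary \ref{WPhi} we may assume that $\la$ is large. Let $j\le n$ be the
smallest index with $l_j\le\la^{1/2}l_n$. If $l_j\ge\la^{1/4}l_n$, put $r=l_j$.
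Otherwise $l_{j-1}>\la^{1/4}l_j$, and we put $r=\nu l_j$ with
$\nu=\lfloor\la^{1/4}/10\rfloor$. By Corollary \ref{WPhi} or Lemma \ref{transl}, in
both cases there is $y$ with
\[
 X:=\WW(y;r,3r)\le C(\Phi+\log\la),\qquad c\la^{1/4}l_n\le r\le\la^{1/2}l_n .
\]
Among the points $x+k\theta+\Z$ with $0\le k<q_{n+1}$, choose $N\ge c\la^{1/4}$ points
$x_i$ such that the intervals $I(x_i,3l_n)$ are disjoint and lie in $I(y,r)$.
The cores of the $I(x_i,l_n)$ are disjoint. By the maximum principle, they lie in the
set where the potential of $I(y,r)$ in $U(y,3r)$ exceeds $1/2$. By Lemma
\ref{area}(ii), one of them has area at most $16X/N$ in $U(y,3r)$. Its area in the
larger domain $U(x_i,\la l_n)$ is smaller still. Apply Lemma \ref{spread} with $s=1$.
\end{proof}

Covering $I(z,Ml_n)$ by intervals $I(x,l_n)$ and applying Lemma \ref{decay} with
$\la/3$, we obtain:

\begin{cor}\label{long}
Let $M\ge1$, $\la\ge9$ and $\la l_n\le1$. The waves in $\Pi^\pm$ of length at least
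$\la l_n$ with an end in $I(z,Ml_n)$ have width at most
$C_0M\la^{-1/8}\Phi+o(\Phi)$, where $C_0=C_0(d_0,d_\infty)$.
\end{cor}

\section{Pull-off Argument: bounded combinatorics}

Fix a side $\Pi=\Pi^\pm$. From now on, leaves of laminations are waves in $\Pi$.
Translating a lamination by an integer changes nothing, and we do so freely.

Let $L\le1$. A wave $\gamma$ is \emph{$(T,L)$-confined} if, for all $j\in[0,T]$, every
wave in $\Pi$ that projects to a subarc of $f^j\circ e\circ\gamma$ has length less
than $L$.

\begin{lem}\label{step}
Let $\FF$ be a $(T,L)$-confined lamination over $G$, with $T\ge1$.

\textup{(i)} If $G$ has no integer in its interior, there is a $(T-1,L)$-confined
lamination over $G+\theta$ of weight at least $\WW(\FF)$.

\textup{(ii)} If $G=I(0,r)$ with $r<1$, there is a $(T-1,L)$-confined lamination of
weight at least $2\WW(\FF)$ over $[-r,0]+\theta$ or over $[0,r]+\theta$.
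\end{lem}

\begin{proof}
Let $\Omega$ and $\tilde f$ be as in Lemma \ref{bubble}.

(i) The interior of $G$ is a free boundary arc of $\Omega$, and each leaf $\gamma$
separates it from infinity. Since $\Omega$ is simply connected, some component of
$\gamma\cap\Omega$ separates it from infinity in $\Omega$. Take the innermost one.
The images of these components under $\tilde f$ form a lamination over
$\tilde f(G)$, which is an integer translate of $G+\theta$.

(ii) Apply (i) to $[-r,0]$ and to $[0,r]$. The images of these intervals are
separated by a gap of length $d_\infty-1$ or $d_0-1$, which is at least $1$. If a leaf
gave the same component in both cases, its image would be a wave longer than $1$,
contrary to confinement. So each leaf is broken into two disjoint subarcs, and
Lemma \ref{twice} applies.
\end{proof}

We call (ii) a \emph{doubling}. It is the only place where we use $d_0,d_\infty\ge2$
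on the given side. In the next lemmas, laminations are assumed to be confined for as
many steps as are applied to them.

\begin{lem}\label{bounded}
A lamination over an interval of length $l_j$ yields, in at most $q_{j+5}$ steps, a
lamination over an interval of length $l_{j+4}$ of at least twice the weight. Just
before the doubling it lies over $I(0,l_{j+4})$.
\end{lem}

\begin{proof}
Since $l_j>4l_{j+4}$, the interval contains $I(z,l_{j+4})$ for some $z\in P_{j+4}$.
No other point of $P_{j+4}$ lies in the interior of $I(z,l_{j+4})$. So we can apply
Lemma \ref{step}(i) until $z$ reaches an integer, and then Lemma \ref{step}(ii).
\end{proof}

\section{Pull-off Argument: unbounded combinatorics}

Lemma \ref{bounded} cannot be used across a large partial quotient, because its time
is then too long for confinement. Instead we stay at the same level and double at
every return.

\subsection{Setting}

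Let $\eps=1/200$ and $N_0=10$. For $0\le i<800$ choose $N_{i+1}\ge2N_i$ with
$C_0N_i(N_{i+1}/2)^{-1/8}\le\eps/4$. Then choose $A\ge100N_{800}$ with
$C_0N_{800}A^{-1/8}\le\eps/2$. These numbers depend only on $d_0,d_\infty$. Call a
level $j$ \emph{parabolic} if $l_j\ge Al_{j+1}$.

Let $j$ be parabolic, and measure lengths in units of $l_{j+1}$. By the definition of
$\Phi$, the $800$ non-negative numbers
\[
 \log\frac{|[0,N_{i+1}]|_\pm}{|[0,N_i]|_\pm}
 +\log\frac{|[-N_{i+1},0]|_\pm}{|[-N_i,0]|_\pm}
\]
add up to at most $2\Phi$. Fix $i$ for which this number is at most $\eps\Phi/2$, and
put $N'=N_i$, $N=N_{i+1}$. A lamination is \emph{central} at level $j$ if it lies
over $I(z,Nl_{j+1})$ for some $z\in P_j$.

In the next two lemmas, $\Phi$ is larger than a constant depending on $d_0,d_\infty$.

\begin{lem}\label{enter}
Let $j$ be parabolic. A lamination over an interval of length at least $l_j$ becomes
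central after discarding weight at most $\eps\Phi$.
\end{lem}

\begin{proof}
Some $z\in P_j$ is within $l_{j+1}$ of the interval. A leaf that is not over
$I(z,Nl_{j+1})$ has an end in $I(z,Nl_{j+1})$, and its length is at least $Al_{j+1}$.
Apply Corollary \ref{long}.
\end{proof}

\begin{lem}\label{return}
Let $j$ be parabolic. A central lamination of weight $w$ yields, in at most
$2q_{j+1}$ steps, a central lamination of weight at least $2w-\eps\Phi$. Just before
the doubling it lies over $I(0,Nl_{j+1})$.
\end{lem}

\begin{proof}
The only point of $P_j$ in $I(z,Nl_{j+1})$ is $z$. So we can move $z$ to $0$ by Lemma
\ref{step}(i), double, and apply Lemma \ref{step}(i) another $q_{j+1}-1$ times. In
units of $l_{j+1}$, the result lies over $[0,N]$ or $[-N,0]$, shifted by $\pm1$. So it
lies over $[1,N-1]$ or over $[-N+1,-1]$.

Discard the leaves that are not over $[-N,N]$. Those with an end in $[-N',N']$ have
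length at least $N/2$. By Corollary \ref{long} their weight is at most
$\eps\Phi/4+o(\Phi)$. The others lie over $[-N',N']$ and have an end in $[-N,-N']$ or
in $[N',N]$. By Lemma \ref{over} and the choice of $i$, their weight is at most
$\eps\Phi/2+C$.
\end{proof}

\subsection{Amplification Theorem}

\begin{thm}\label{ampl}
There is $C_1=C_1(d_0,d_\infty)$ with the following property. Let $m\ge1$ and
$\la=e^{C_1m}$, and assume that $\Phi$ is large enough in terms of $m$, $d_0$,
$d_\infty$. Then for some side and some level $n_*$ there is a lamination over
$[0,l_{n_*+1}]$ whose leaves have length less than $\min(2\la l_{n_*},1)$ and whose
weight is at least $(3/2)^{m-1}\Phi/25$.
\end{thm}

\subsection{The initial lamination}

Choose a side, $n$, $z\in P_n$ and $B$ in the definition of $\Phi$ such that
$\log(|J|_\pm/|B|_\pm)\ge\Phi/2$, where $J=I(z,100\,l_n)$. In the half-plane
coordinate, take the semicircles centered at the midpoint of $B$, with radii between
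$|B|_\pm/2$ and $\min(|J|_\pm,1)/2$. They lie over $B$ and have an end in $J$. Since
$|J|_\pm\le201$, their weight is at least $\Phi/7$ for large $\Phi$. The map $e$ is
injective on their union.

If $n$ is not parabolic, all these leaves have an end in $I(z,100Al_{n+1})$. If $n$
is parabolic, each leaf either has such an end or lies over $I(z,Al_{n+1})$. So there
is a sublamination $\FF_0$ of weight at least $\Phi/14$ for which one of the
following holds:

\smallskip
\noindent(I) $n_0:=n$ is parabolic, and $\FF_0$ is central at this level;

\noindent(II) $n_0:=n+1$, and $\FF_0$ lies over an interval of length $l_{n_0}$.
\smallskip

\noindent In both cases, all its leaves have an end in $I(z,100Al_{n_0})$.

Let $n_*$ be the smaller of $n_0+4m$ and the first parabolic level $\ge n_0$. Then
$l_{n_0}\le A^{4m}l_{n_*}$. Put $T=2mq_{n_*+1}$ and $L=\min(2\la l_{n_*},1)$.

\subsection{Confinement}

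\begin{lem}\label{confine}
For a suitable $C_1$, the leaves of $\FF_0$ that are not $(T,L)$-confined have weight
at most $\Phi/100+o(\Phi)$.
\end{lem}

\begin{proof}
Suppose first that $R=\la l_{n_*}<1/2$. Cover $I(z,100Al_{n_0})$ by at most
$CA^{4m}$ intervals $I(x,l_{n_*})$, and orient each leaf so that it starts in one of
them. A leaf that does not escape is $(T,2R)$-confined, since $\gamma_j$ then meets
$\Gamma$ only in an open interval of length $2R$. Apply Lemma \ref{spread} with
$s=2m$. By Lemmas \ref{area}(ii) and \ref{decay},
$\mathcal A\le C\la^{-1/8}\Phi+C_\la\sqrt\Phi$. So the escaping leaves have weight at most
\[
 CA^{4m}D^{12m}\la^{-1/16}\,\Phi+o(\Phi).
\]
Choose $C_1$ so that the coefficient of $\Phi$ is at most $1/100$ for all $m\ge1$.

Suppose now that $\la l_{n_*}\ge1/2$. Then $L=1$ and $T\le4m\la$. A wave of length at
least $1$ meets its translate by $1$, so its Euclidean diameter is at least $1$. The
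iterates $f^j$, $j\le4m\la$, are equicontinuous, uniformly in $b$. Hence a leaf that
is not confined has Euclidean diameter at least $c_m>0$. The leaves project
injectively to $\C/\Z$, and start in a fixed compact annulus there. So these leaves
have weight at most $C_m$.
\end{proof}

\subsection{Proof of the Amplification Theorem}

Discard the leaves of Lemma \ref{confine}. For large $\Phi$, weight at least
$\Phi/20$ remains. We proceed in rounds, each containing one doubling.

Suppose that the current lamination lies over an interval of length $l_j$, as in case
(II). If none of the levels $j,\dots,j+3$ is parabolic, apply Lemma \ref{bounded}.
Otherwise make the lamination central at the first parabolic one by Lemma
\ref{enter}, and apply Lemma \ref{return}. Once the lamination is central, as in case
(I), every further round is an application of Lemma \ref{return} at the same level.

Each of the first $m$ rounds takes at most $2q_{n_*+1}$ steps, so confinement lasts
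through all of them. A round turns a weight $w\ge\Phi/20$ into a weight at least
$2w-3\eps\Phi\ge\frac32w$. Stop just before the $m$th doubling. The lamination then
lies over $I(0,l_{n_*})$ or over $I(0,Nl_{n_*+1})$, hence over $[0,l_{n_*+1}]$. Its
leaves are shorter than $L$, and its weight is at least
$(3/2)^{m-1}\Phi/20-\eps\Phi$. \qed

\begin{cor}[A priori bounds]\label{bounds}
$\Phi\le C(d_0,d_\infty)$ for every Herman quasicircle.
\end{cor}

\begin{proof}
The leaves in Theorem \ref{ampl} have their ends in $I(0,L)$. Let $j\le n_*$ be the
largest level with $100\,l_j\ge L$. Then $n_*-j\le2\log_2\la+2\le Cm$. By Lemma
\ref{over} and \eqref{chain}, the lamination has weight at most $C_2m\Phi$, where
$C_2=C_2(d_0,d_\infty)$. Fix $m$ with $(3/2)^{m-1}>25C_2m$. Since $\Phi$ is finite,
the conclusion of Theorem \ref{ampl} is false for this $m$. So $\Phi$ is below the
corresponding threshold.
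\end{proof}

\section{Realization and rigidity}

\subsection{Geometry of the atoms}

We use Yoccoz's Lemma \cite[Lemma 4.1]{dFdM}. \emph{Let
$\Delta_1,\dots,\Delta_{a+1}$ be consecutive intervals of the line, and let $g$ be a
$C^3$ diffeomorphism with negative Schwarzian derivative on
$\Delta=\Delta_1\cup\dots\cup\Delta_a$ such that $g(\Delta_k)=\Delta_{k+1}$. If
$|\Delta_1|,|\Delta_a|\ge\sigma|\Delta|$, then
$|\Delta_k|\asymp|\Delta|/\min(k,a+1-k)^2$, with constants depending only on $\sigma$.}

In this subsection $|\cdot|$ is either of $|\cdot|_\pm$. Let an atom $\Delta$ of level
$n$ be divided into the consecutive atoms $\Delta_1,\dots,\Delta_a$ of level $n+1$. By
Corollary \ref{bounds}, the two first and the two last of them are comparable to
$\Delta$, and to the atom of level $n$ adjacent on that side. The translation by
$s_{n+1}$ carries each of $\Delta_2,\dots,\Delta_{a-1}$ to its neighbor. So Yoccoz's
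Lemma applies, and we obtain:

\smallskip
\noindent(G1) adjacent atoms of the same level are comparable;

\noindent(G2) $|\Delta_k|\asymp|\Delta|/\min(k,a+1-k)^2$.
\smallskip

\noindent Every atom is divided within two levels. So there is
$\mu=\mu(d_0,d_\infty)<1$ such that

\smallskip
\noindent(G3) an atom $\Delta'\subset\Delta$ of level $n+k$ has
$|\Delta'|\le C\mu^k|\Delta|$.
\smallskip

The next lemma is a form of the fine grid criterion of \cite{dFdM}.

\begin{lem}\label{qs}
Let $|\cdot|_1$ and $|\cdot|_2$ be two such lengths, coming from any sides of any two
Herman quasicircles with the same $\theta$. Then the identity of $\R$ is uniformly
quasisymmetric from $|\cdot|_1$ to $|\cdot|_2$.
\end{lem}

\begin{proof}
For an interval $I$, let $n(I)$ be the first level at which $I$ contains an atom. Let
$\hat I$ be the parent of such an atom; put $\hat I=[0,1]$ if $n(I)=-1$. By (G1),
$|I|$ is comparable to the sum of the atoms of level $n(I)$ contained in $I$. If
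$n(I)\ge0$, these lie in at most two adjacent atoms of level $n(I)-1$. So by (G1) and
(G2), the ratio $|I|/|\hat I|$ is the same for both lengths, up to a bounded factor.

Let $I\subset I'$ and $k=n(I)-n(I')$. Apply (G1) and (G2) along the chain of ancestors
of $\hat I$. It shows that the two values of $|I|/|I'|$ differ by a factor at most
$C^{k+1}$. By (G1) and (G3), $|I|/|I'|\le C\mu^k$. If $I$ is a half of $I'$ for
$|\cdot|_1$, then $k$ is bounded, and so $|I|_2\ge c|I'|_2$.
\end{proof}

Apply this to the two sides of one curve. The welding homeomorphism of $H$ is
uniformly quasisymmetric, so it is also the welding of a $K$-quasicircle, with
$K=K(d_0,d_\infty)$. A quasicircle is determined by its welding up to a M\"obius map.
Hence \emph{$H$ is a $K$-quasicircle.}

\subsection{Realization}

\begin{lem}\label{compact}
Let $f_{b_k}$ have Herman quasicircles $H_k$ with rotation numbers
$\theta_k\to\theta\notin\mathbb Q$. Then $b_k$ has a subsequence converging in $\C^*$,
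and the limit map has a Herman quasicircle with rotation number $\theta$.
\end{lem}

\begin{proof}
By \S\ref{descr} we may assume that $b_k\to b\in\C^*$. The Riemann map of the outer
side of $H_k$, normalized to fix $1$ and $\infty$, extends to a uniformly
quasiconformal map $h_k$ of the sphere. The curves $H_k$ separate $0$ from $\infty$ and
lie in a fixed annulus. So a subsequence of the $h_k$ converges to a homeomorphism.
With $\psi_k^+(0)=0$, the parametrization of $H_k$ is $\phi_k=h_k\circ e\circ\psi_k^+$.

For fixed $n$, the partitions of level $n$ for $\theta_k$ converge to the one for
$\theta$. By (G2) and (G3), for large $k$ their atoms have $|\cdot|_+$-length between
$c(n,\theta)>0$ and $C\mu^n$. So the $\psi_k^+$ and their inverses are equicontinuous.
Along a subsequence, $\phi_k$ converges to a parametrization $\phi$ of a quasicircle
separating $0$ from $\infty$, with $\phi(0)=1$ and $f_b(\phi(x))=\phi(x+\theta)$.
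\end{proof}

By \cite[Theorem C]{L1}, for every $\theta$ of bounded type some $f_b$ has a Herman
quasicircle with rotation number $\theta$. These numbers are dense. So Lemma
\ref{compact} gives existence for all irrational $\theta$.

\subsection{Rigidity}

Let $S\subset\C^*$ be the set of parameters with a Herman quasicircle of rotation
number $\theta$. By Lemma \ref{compact}, $S$ is compact. Take $b,\tilde b\in S$, with
curves $H$ and $\tilde H$. We show by the usual pullback argument that $f_b$ and
$f_{\tilde b}$ are quasiconformally conjugate.

By Lemma \ref{qs}, the conjugacy $H\to\tilde H$ fixing $1$ extends quasiconformally to
both sides. This gives a quasiconformal map $h_0$ of the sphere. We can arrange that
near $0$ and $\infty$ it is a rotation in the B\"ottcher coordinates. The map $h_0$
matches the three critical values. So it has a lift $h_1$ fixing $0,1,\infty$, with
$f_{\tilde b}\circ h_1=h_0\circ f_b$. The curve $H$ is the only loop of $f_b^{-1}(H)$
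that borders both the component containing $0$ and the one containing $\infty$.
Hence $h_1(H)=\tilde H$, and $h_1=h_0$ on $H$.

On the outer side, the isotopy classes of such extensions, relative to $H$ and to a
neighborhood of $\infty$, are parametrized by a real twist $t$. Lifting acts by
$t\mapsto t/d_\infty+\mathrm{const}$. Choose $t$ to be the fixed point, and do the same
at $0$. Then $h_1$ is isotopic to $h_0$ relative to $H$ and to a neighborhood $Q$ of
$\{0,\infty\}$. The successive lifts $h_k$ are uniformly quasiconformal, and
$h_{k+1}=h_k$ on $f_b^{-k}(Q)$. These sets exhaust the Fatou set, which is dense. So the
$h_k$ converge to a quasiconformal conjugacy $h$.

Suppose that $b\ne\tilde b$. Multiply the Beltrami coefficient of $h$ by a complex
parameter and solve the Beltrami equation, fixing $0,1,\infty$. This gives a holomorphic
disk of parameters in $S$ through $b$ and $\tilde b$. So $b$ is an interior point of $S$.
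Thus, if $S$ had two points, it would be open as well as compact in $\C^*$, which is
impossible.

Hence $S=\{b(\theta)\}$. Continuity of $b(\theta)$ follows from uniqueness and Lemma
\ref{compact}. The Main Theorem is proved.

\end{document}
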